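# Backward uniqueness fails for the parabolic Pucci equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the parabolic Pucci equations $\partial_tu=\mathcal M^\pm(D^2u)$ do not have the backward uniqueness property, for any ellipticity constants $\lambda<\Lambda$ and in any dimension $n\ge2$. In a cube, two different solutions with smooth initial data and the same $C^\infty$ lateral data can coincide from a finite time on. The same holds for the maximum of two heat operators that differ in one diffusion coefficient. The proof uses the corner of the operator to turn very small boundary data into changes of order one in the linearized coefficients. These changes drive the difference of the two solutions to infinite frequency in finite time.

## 1. Introduction

Uniformly parabolic equations damp the difference between two states, but one does not expect them to erase it. If two solutions of the heat equation have the same lateral data and agree at one time, then they agreed at all earlier times. Together with unique continuation in space, this principle underlies the study of nodal sets and of the singular points of interfaces.

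We ask whether it survives for the basic fully nonlinear equations. Let $\Omega=(0,\pi)^n$ and consider
$$
\partial_tu=F(D^2u)\ \text{ in }\Omega\times(0,T],\qquad u(\cdot,0)=f,\qquad u=g\ \text{ on }\partial\Omega\times(0,T].\tag{1.1}
$$
The main examples are the Pucci operators
$$
\mathcal M^+(M)=\sup_{\lambda I\le A\le\Lambda I}\operatorname{tr}(AM),\qquad \mathcal M^-(M)=\inf_{\lambda I\le A\le\Lambda I}\operatorname{tr}(AM).
$$
We show that the answer is negative as soon as $\lambda<\Lambda$ and $n\geq 2$.

### 1.1. History and motivation

Casey, Mihaila, Soria-Carro and Torres-Latorre [CMST] study a parabolic segregation problem with fully nonlinear diffusion, whose elliptic version was treated in [CPQT]. They prove that the regular part of the free boundary is a $C^{1,\alpha}$ hypersurface. They leave the singular part open, and point out that tools such as Almgren's monotonicity formula are missing even for the single equation $\partial_tu=F(D^2u)$. This raises the question of which continuation principles of the linear theory hold for such equations.

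The known positive results require a regular nonlinearity. For $F$ of class $C^{1,1}$ near the origin, Armstrong and Silvestre [AS] proved strong unique continuation in the elliptic case, and Banerjee and Garofalo [BG] proved its space-like parabolic version. This assumption excludes all nonlinear positively homogeneous operators, and [AS] singles out the Pucci equations as an open case. Similarly, if $F$ is smooth and two solutions of (1.1) are smooth up to the boundary, their difference solves a linear equation with Lipschitz coefficients. Backward uniqueness then follows from the theorem of Lions and Malgrange [LM].

For linear equations with rougher coefficients there are counterexamples, beginning with Pliś [P] and Miller [M]; see [DP] for the sharp modulus of continuity in time. They pass the solution from one Fourier mode to a higher one infinitely many times, and we use this idea. In those constructions the coefficients are chosen to fit the solution. Here the equation is fixed, and only the data can be chosen. We know of no earlier counterexample for the Pucci equations themselves.

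We also borrow ideas from control theory. Caloric functions with compact support in time go back to Tychonoff and to Jones [J], and the series in Lemma 4.2 follow the flatness method [LMR]. Linearizing along an auxiliary trajectory is Coron's return method; see [CGR] for parabolic systems. Controlling the low modes while the high ones decay is the strategy of Lebeau and Robbiano [LR].

### 1.2. Properties of $F$

We write $s^-=\max\{-s,0\}$ and assume:

(i) *Ellipticity and convexity.* $F$ is uniformly elliptic and convex.

(ii) *A corner.* There are a symmetric matrix $M_0$, constants $\Lambda_0>0$ and $\theta\in(0,1)$, and a $C^2$ function $\mathfrak e$ with $\mathfrak e(N)=N_{nn}+O(|N|^2)$, such that for small $N$,
$$
F(M_0+N)=F(M_0)+\Lambda_0\big(\operatorname{tr}N+(1-\theta)\,\mathfrak e(N)^-\big).
$$

**Remark 1.1 (Examples).** For $\mathcal M^+$ with $\lambda<\Lambda$, take $M_0=\operatorname{diag}(1,\dots,1,0)$, $\Lambda_0=\Lambda$ and $\theta=\lambda/\Lambda$. Let $\mathfrak e(N)$ be the least eigenvalue of $M_0+N$, which is simple. For the operator $\max\{\Delta u,\ \Delta u-(1-\theta)u_{nn}\}$, take $M_0=0$ and $\mathfrak e(N)=N_{nn}$.

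### 1.3. Main results and strategy

**Theorem 1.2 (Failure of backward uniqueness).** *Let $n\ge2$ and $T>0$, and let $F$ satisfy (i) and (ii). There exist $T_*\in(0,T)$, $g\in C^\infty(\overline\Omega\times[0,T])$ and $f_1,f_2\in C^\infty(\overline\Omega)$, with $f_1=f_2=g(\cdot,0)$ on $\partial\Omega$, such that the corresponding solutions $u_1,u_2$ of (1.1) satisfy*
$$
u_1(\cdot,t)\not\equiv u_2(\cdot,t)\ \text{ for }0\le t<T_*,\qquad u_1(\cdot,t)\equiv u_2(\cdot,t)\ \text{ for }T_*\le t\le T.
$$
*Moreover, $f_2$ may be replaced by any continuous function with the same boundary values that is uniformly close enough to it. The smooth datum $g$ then depends on this function.*

**Corollary 1.3 (Pucci equations).** *For all $n\ge2$ and $0<\lambda<\Lambda$, the conclusion of Theorem 1.2 holds for $\mathcal M^+$ and $\mathcal M^-$. In particular, the segregation problem of [CMST] with $F^\pm=\mathcal M^\pm$, posed in $\Omega$, is not backward unique.*

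Indeed, $u\mapsto-u$ exchanges the two Pucci equations. After adding a constant, the two solutions for $\mathcal M^-$ are positive, so they are one-phase solutions of the segregation problem. The corollary also rules out any frequency formula or logarithmic convexity inequality for differences of solutions that would imply backward uniqueness.

We now describe the proof. Subtracting $\frac12M_0x\cdot x+F(M_0)t$ and rescaling time, **we assume from now on that $M_0=0$, $F(0)=0$ and $\Lambda_0=1$.** Small solutions then almost solve
$$
\partial_tU=\Delta_*U+\psi(U_{nn}),\qquad \Delta_*=\sum_{i<n}\partial_{ii},\qquad\psi(s)=\max\{s,\theta s\}.\tag{1.2}
$$
The linearization of (1.2) depends on the sign of $U_{nn}$ but not on its size. We use this in two ways.

First, $U_{nn}$ can be any caloric function $E(x_1,t)$. Such a function can change sign infinitely often while tending to zero, with all its derivatives, in finite time. The diffusivity in the $x_n$ direction then alternates between $\theta$ and $1$. Modes oscillating in $x_1$ and modes oscillating in $x_n$ can thus overtake each other in turn, at increasing frequencies.

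Second, each new mode must be created and each old one removed, along with all the errors. For this we keep an interface $\{U_{nn}=0\}$ in the cube and bend it slightly by means of the lateral data. Bending acts on $v=u_2-u_1$ as a source carried by a hyperplane. We show that this source controls all the relevant modes at a cost much smaller than the gain from one exchange.

**Remark 1.4 (Open problem).** Theorem 1.2 concerns two solutions with common nonzero lateral data. It does not decide whether a single nonzero solution of a Pucci equation can vanish on an open set in space, or how large its critical nodal set can be. The proof also uses the product structure of the cube.

### 1.4. Organization of the paper

Section 2 collects classical estimates and fixes the parameters. Section 3 constructs $u_1$, and Section 4 shows how to steer $u_2-u_1$. Section 5 proves Theorem 1.2. Appendix A contains two lemmas on the heat equation.

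## 2. Preliminaries

### 2.1. Notation

We write $x=(x_1,x')$, $v(t)=v(\cdot,t)$ and $p=2n+2$. Hölder spaces in $(x,t)$ are parabolic. We set $\psi'=1$ on $(0,\infty)$ and $\psi'=\theta$ on $(-\infty,0]$. The positive constants $C$, $c$ and $\alpha<1$ depend only on $n$ and $F$.

### 2.2. Classical estimates

We use the following facts on time intervals of length at most one; see [L, LSU, W, CKS].

**(E1)** For continuous compatible data, (1.1) has a unique viscosity solution, and the comparison principle holds. The solution is classical in the interior. On backward cylinders it satisfies the Evans–Krylov estimate $[D^2u]_{C^\alpha(Q_{r/2})}\le Cr^{-2-\alpha}\|u\|_{L^\infty(Q_r)}$.

**(E2)** Let $(a_{ij})$ be measurable and uniformly elliptic. If $w\in W^{2,1}_{n+1,\rm loc}$ is continuous up to the boundary and $\partial_tw-a_{ij}w_{ij}\le f$, then $\sup w\le\sup_{\partial_p}w+C\|f^+\|_{L^{n+1}}$.

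**(E3)** If instead $\partial_tw=a_{ij}w_{ij}$ and $w$ has zero lateral values, then the $C^\alpha$ seminorm of $w$ on $\overline\Omega\times\{t\ge t_0+s\}$ is at most $Cs^{-\alpha/2}\|w(t_0)\|_\infty$.

**(E4)** Weak solutions of $\partial_tw-\operatorname{div}(A\nabla w)=\operatorname{div}\mathbf f$, with $A$ measurable and uniformly elliptic, satisfy $\sup|w|\le\sup_{\partial_p}|w|+C\|\mathbf f\|_{L^p}$, since $p>n+2$. They also satisfy the interior De Giorgi–Nash estimate.

We also use the Schauder and $W^{2,1}_p$ estimates for the heat equation.

### 2.3. Parameters

The construction consists of cycles indexed by $j\ge j_0$, with $j_0$ large. We usually omit the index. Set
$$
k=j^4,\quad\tau=j^{-2},\quad P=k^2\tau=j^6,\quad\sigma=\frac\tau{\log j},\quad R=k\log j,\quad h=R^{-2},
$$
$$
\delta=e^{-\frac12P\log j},\qquad\rho=e^{-P\log^3j},\qquad\eta=e^{-P\log^4j}.
$$
The letter $K$ stands for $\exp(CP/\log j)$, where $C$ may change from line to line. Thus
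$$
j^C+e^{CR}+e^{C/\sigma^2}+e^{Ck^2\sigma}+\eta_j/\eta_{j+1}\le K,\qquad e^{-R^2\sigma}=\delta^2.
$$
For large $j$, each number in the list
$$
1/K,\quad e^{-P},\quad\delta,\quad e^{-R^2\tau},\quad\rho,\quad\eta\tag{2.1}
$$
is smaller than any fixed power of the preceding one. We fix the constants
$$
b=\theta^{-1/4},\quad\Gamma_1=\frac3{1-b^{-2}},\quad\Gamma_2=\frac{4+b}{b^2-b},\quad\Gamma_3=6+b+\Gamma_1+b\Gamma_2,\quad c_0=\tfrac12\min\{1,b-1\}.
$$
The $j$-th cycle is $[t_j,t_{j+1}]$, where $t_{j_0}=0$ and
$$
s_j=t_j+3\sigma,\qquad s_j'=s_j+(\Gamma_1+2)\tau,\qquad t_{j+1}=s_j'+2\sigma+\Gamma_2\tau.
$$
We call $[s_j,s_j']$ the *slow phase* and $[s_j'+2\sigma,t_{j+1}]$ the *fast phase*. For large $j_0$ we have $T_*:=\lim t_j<\min\{1,T\}$.

## 3. The background solution

### 3.1. The reference equation

**Lemma 3.1.** *There are $\vartheta\in[1,2]$ and a caloric function $E(x_1,t)$ on $(-2,5)\times[t_j,t_{j+1}]$, with $|E|\le K\eta$, such that the following holds with*
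$$
m(t)=\vartheta\eta\min\{1,e^{R^2(t-s_j'-2\sigma)}\}.
$$

1. *$E=\eta_j$ for $t\le t_j+\sigma$, and $E=\eta_{j+1}$ in the fast phase.*
2. *$E=-m(t)R^{-1}\sinh(R(x_1-h))$ in the slow phase.*
3. *The set $\{|E|\le2\delta m,\ 0<x_1<\pi\}$ has measure at most $\delta^c$.*

*Proof.* Let $m_1$ be the function $m$ with $\vartheta=1$. By Lemma A.1, a caloric function can be switched off in time $\sigma$ while its size grows by at most a factor $K$. By linearity it can also be switched on. We thus obtain caloric functions $E_0,E_1$, bounded by $K\eta$, as follows:

- $E_0$ equals $\eta_j$ for $t\le t_j+2\sigma$, vanishes on $[s_j,s_j']$, and equals $\eta_{j+1}$ for $t\ge s_j'+\sigma$.
- $E_1$ equals $-m_1R^{-1}\sinh(R(x_1-h))$ on $[t_j+2\sigma,s_j'+\sigma]$, and vanishes outside $[t_j+\sigma,s_j'+2\sigma]$.

Then $E=E_0+\vartheta E_1$ satisfies 1 and 2. Everywhere, $\max\{|E_0|,|E_1|\}\ge m_1|x_1-h|/K$. Hence, for fixed $(x_1,t)$, the set of $\vartheta\in[1,2]$ with $|E|\le4\delta m_1$ has measure at most $\min\{1,K\delta/|x_1-h|\}$. Fubini's theorem gives a value of $\vartheta$ for which 3 holds. ∎

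Define
$$
a=\psi'(E),\qquad L=\Delta_*+a\,\partial_{nn}.
$$
In the fast phase $a=1$. In the slow phase $L$ is independent of time, with $a=1$ for $x_1<h$ and $a=\theta$ for $x_1>h$.

Let $S(t,s)$ be the propagator of $\partial_t-L$ in $\Omega$ with zero lateral data. For $\nu=(\nu_2,\dots,\nu_n)$ put
$$
\Sigma_\nu(x')=\prod_{i=2}^n\sin\nu_ix_i,\qquad\kappa_\nu=\sum_{1<i<n}\nu_i^2+a\nu_n^2.
$$
On functions $\varphi(x_1)\Sigma_\nu$ the propagator acts through $\partial_t\varphi=\varphi''-\kappa_\nu\varphi$. It is a contraction in $L^2$. By the maximum principle, it is also a contraction in the supremum norm on continuous functions vanishing on $\partial\Omega$. Using $\kappa_\nu\ge\theta|\nu|^2$ and summing over $\nu$, we get
$$
\|S(t,s)\|_{L^2\to L^\infty}\le K\qquad\text{if }t-s\ge\sigma/2.\tag{3.1}
$$

### 3.2. Bending the interface

Let $\Omega^\sharp=(-1,4)\times(\mathbb R/2\pi\mathbb Z)^{n-1}$.

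**Definition 3.2.** Let $[t_0,t_0+2\sigma]$ lie in the slow phase, and let $e^{-\Gamma_3P}\le\varepsilon\le e^{-c_0P/2}$. A *control of size $\varepsilon$ starting at $t_0$* is a solution $W$ of $\partial_tW=LW$ in $\Omega^\sharp$ with these properties:

- $W$ is a trigonometric polynomial in $x'$, is smooth in $t$, and vanishes for $t\notin(t_0,t_0+\sigma)$.
- $W$ and its derivatives of order at most four, with at most one in $x_1$, are bounded by $K\varepsilon\,m(t)$.

Its *displacement* and its *layer* are
$$
\gamma(x',t)=\frac{W_{nn}(h,x',t)}{m(t)},\qquad\{|x_1-h-\gamma|\le\omega,\ t_0<t<t_0+2\sigma\},\quad\text{where }\omega=\varepsilon^{1+\frac1{2p}}.
$$

We call the interval $(t_0,t_0+2\sigma)$ *active*. Each cycle will contain finitely many controls, with disjoint active intervals. All other times are *quiet*. Put $\tilde a=a$ at quiet times and $\tilde a=a(x_1-\gamma)$ at active times, and let $\tilde L=\Delta_*+\tilde a\,\partial_{nn}$. Finally, let
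$$
U_j=\tfrac12\eta_j(x_n^2-x_1^2).
$$
By (ii), $U_j$ is a stationary solution of $\partial_tu=F(D^2u)$.

**Proposition 3.3.** *For every such family of controls there is $g\in C^\infty(\overline\Omega\times[t_j,t_{j+1}])$ such that the solution $u$ with lateral data $g$ and $u(t_j)=U_j$ has the following properties.*

1. *$u=g=U_j$ near $t_j$, and $u=g=U_{j+1}$ near $t_{j+1}$. The derivatives of $g$ of order $i\geq 0$ are bounded by $C_iK\eta\rho^{-2i}$.*
2. *Up to any given time, $g$ depends only on the controls that start before that time.*
3. *Outside the layers and a set of measure at most $\delta^c$,*
$$
\Big|F(D^2u+N)-F(D^2u)-\sum_{i<n}N_{ii}-\tilde aN_{nn}\Big|\le\rho|N|\qquad\text{for all }|N|\le\eta\rho.\tag{3.2}
$$

*Proof.* Let $W$ be the sum of the controls.

**Step 1: The position of the interface.** Let $\tilde q$ be the weak solution of
$$
\partial_t\tilde q=\Delta_*\tilde q+\partial_{nn}\psi(E+\tilde q)\quad\text{in }\Omega^\sharp\times(t_j,t_{j+1}],\qquad\tilde q=W_{nn}\ \text{ on the parabolic boundary}.
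$$
It is obtained by smoothing $\psi$ and passing to the limit with the energy and De Giorgi–Nash estimates. It is unique: the difference $z$ of two solutions has zero mean in $x_n$, and testing with $(-\partial_{nn})^{-1}z$ gives $z=0$, since $\psi$ is increasing.

Put $q=E+\tilde q$ and $\hat a=\psi'(q)$. Since $\partial_nE=0$, the function $z=\tilde q-W_{nn}$ has zero lateral values and solves
$$
\partial_tz-\Delta_*z-\partial_n(\hat a\,\partial_nz)=\partial_n\big((\hat a-a)W_{nnn}\big).\tag{3.3}
$$
We claim that
$$
|\tilde q|\le\delta^2m\ \text{ at quiet times},\qquad|\tilde q-W_{nn}|\le K\varepsilon^{1+1/p}m\ \text{ at active times}.\tag{3.4}
$$
Before the first control, $\tilde q=0$. Suppose the first bound holds at the starting time $t_0$ of a control. Apply (E4) to (3.3) on $(t_0,t)$. Since $m$ is increasing, this gives $|\tilde q(t)|\le K\varepsilon m(t)$ on the active interval. As $|E|\ge m|x_1-h|$, it follows that $\hat a=a$ unless $|x_1-h|\le K\varepsilon$. A second application of (E4) gives the second bound in (3.4).

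From $t_0+\sigma$ until the next control, the maximum principle gives $|\tilde q|\le m(t_0+\sigma)$. This is at most $\delta^2m(t)$ for $t\ge t_0+2\sigma$, which proves (3.4). The argument also shows that
$$
|W|+|\tilde q|\le C\delta^2\eta\quad\text{throughout the cycle}.\tag{3.5}
$$

At active times write $y=x_1-h$. By (3.4) and $|\gamma|\le K\varepsilon$,
$$
\frac qm=\frac{\sinh R\gamma-\sinh Ry}R+O\big(K\varepsilon|y-\gamma|+K\varepsilon^{1+1/p}\big).
$$
So outside the layer, $q$ has the sign of $\gamma-y$ and $|q|\ge m\omega/2$. At quiet times we use (3.4) and part 3 of Lemma 3.1. Altogether, outside the layers and a set of measure at most $\delta^c$, we have in $\Omega$
$$
|q|\ge\delta m\qquad\text{and}\qquad\psi'(q)=\tilde a.\tag{3.6}
$$

**Step 2: From the model to the equation.** Let $G(x_1,t)$ solve $\partial_tG-G_{11}=\psi(E)$ in $(-1,4)$, with $G=-\eta x_1^2/2$ on the parabolic boundary. Let $\tilde U$ solve
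$$
\partial_t\tilde U-\Delta\tilde U=\psi(q)-\psi(E)-\tilde q\quad\text{in }\Omega^\sharp,\qquad\tilde U=W\ \text{ on the parabolic boundary}.
$$
The Fourier coefficients in $x_n$ of $\tilde U_{nn}$ and of $\tilde q$ solve the same linear problems, so $\tilde U_{nn}=\tilde q$. By (3.5), $|\tilde U|\le C\delta^2\eta$. Therefore
$$
U=\tfrac12Ex_n^2+G+\tilde U
$$
solves (1.2), and $U_{nn}=q$. It equals $U_j$ for $t\le t_j+\sigma$, and we extend it by $U_j$ to earlier times. The De Giorgi–Nash and Schauder estimates give $\|U\|_{C^{2,\alpha}}\le K\eta$ for $x\in(-\frac12,\frac72)^n$.

Let $U^\rho$ be the convolution of $U$ with a standard mollifier that is radial in $x$ and supported in $B_\rho\times(0,\rho^2)$. It uses only past values of $U$, and it leaves the harmonic polynomials $U_j,U_{j+1}$ unchanged. For now take $g=U^\rho$.

By (ii), $|\partial_tU^\rho-F(D^2U^\rho)|\le K\eta\rho^\alpha$. Comparison gives
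$$
|u-U^\rho|+|u-U|\le K\eta\rho^\alpha.\tag{3.7}
$$
At distance at least $\delta$ from $\partial\Omega$, (E1) gives $[D^2u]_{C^\alpha}\le K\eta\delta^{-3}$. Interpolating with (3.7) on balls of radius $\rho^{\alpha/4}$, we obtain $|D^2u-D^2U|\le\eta\rho^c$ at those points. There, for $|N|\le\eta\rho$,
$$
\mathfrak e(D^2u+N)=q+O(\eta\rho^c).
$$
By (2.1), the error is much smaller than $\delta m$. So wherever (3.6) also holds, $F$ is $C^2$ on the ball of radius $\eta\rho$ about $D^2u$, with derivative $\operatorname{diag}(1,\dots,1,\tilde a)+O(K\eta)$. This gives (3.2).

**Step 3: Returning to a polynomial.** In the fast phase, $E=\eta_{j+1}$ and $q\ge\eta_{j+1}/2$. Thus $\tilde U$ and $G+\eta_{j+1}x_1^2/2$ are caloric, and their sum is $U-U_{j+1}$.

For $t\ge s_j'+3\sigma$, the operator $F$ equals the trace within distance $\eta_{j+1}/4$ of $D^2U^\rho$. By (3.7) and Lemma A.2, $u-U^\rho$ is caloric for $t\ge s_j'+4\sigma$. It extends across $\partial\Omega$ by odd reflection. For these times we can therefore write
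$$
u=U_{j+1}+z_1(x_1,t)+z_2(x,t),\qquad|z_1|\le K\eta,\quad|z_2|\le C\delta^2\eta,
$$
with $z_1,z_2$ caloric in a fixed neighborhood of $\overline\Omega$.

Let $t'=s_j'+4\sigma$. Switch off $z_1$ and $z_2$ during $(t',t'+\sigma)$ by Lemma A.1, applied in dimensions one and $n$ respectively. The resulting caloric function $\hat u$ equals $u$ up to time $t'+\sigma/4$, and equals $U_{j+1}$ from time $t'+\sigma$ on. For $t\ge t'+\sigma/8$, interior estimates give $|D^2\hat u|\le K\eta$ and $\hat u_{nn}\ge\eta_{j+1}/2$. Hence $\hat u$ solves the nonlinear equation and satisfies (3.2).

Replace $u$ and $g$ by $\hat u$ for $t\ge t'+\sigma/4$. Join $U^\rho$ to $\hat u$ by a cutoff in time on $(t'+\sigma/8,t'+\sigma/4)$, where they have the same lateral values. Properties 1–3 follow. ∎

## 4. Control of the difference

Let $u_1=u$ be given by Proposition 3.3 in successive cycles. Let $u_2$ be another solution with the same lateral data, and put $v=u_2-u_1$. Then $v$ solves a linear uniformly parabolic equation with zero lateral values. In particular, $\|v(t)\|_\infty$ is nonincreasing.

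We will compare $v$ with functions $w\in W^{2,1}_p$ that have zero lateral values and satisfy $\|D^2w\|_{L^p}\le\eta\rho^2$. For such $w$, the set $\{|D^2w|>\eta\rho\}$ has measure at most $\rho$. Write $F(D^2u_2)-F(D^2u_1+D^2w)=a_{ij}(v-w)_{ij}$, with $(a_{ij})$ measurable and uniformly elliptic. Then (3.2) and Hölder's inequality give
$$
\big|(\partial_t-a_{ij}\partial_{ij})(v-w)\big|\le|\partial_tw-\tilde Lw|+C|D^2w|\mathbf 1_{\rm layers}+f_0,\qquad\|f_0\|_{L^{n+1}}\le\delta^c\|D^2w\|_{L^p}.\tag{4.1}
$$

### 4.1. Quiet times

**Lemma 4.1.** *If $[t',t'']$ is a quiet interval in the $j$-th cycle and $\|v(t')\|_{C^\alpha}\le B\le\eta^2$, then*
$$
\|v(t'')-S(t'',t')v(t')\|_\infty\le\delta^cB.
$$

*Proof.* Let $w_0$ be the Fejér mean of degree $d$ of the odd periodic extension of $v(t')$. Then $\|w_0-v(t')\|_\infty\le CBd^{-\alpha}$. Put $w=S(\cdot,t')w_0$. Each of its modes solves a one-dimensional heat equation with potential $O(d^2)$, so $\|D^2w\|_{L^p}\le Cd^CB$. By (4.1) and (E2), the quantity to be estimated is at most $CB(d^{-\alpha}+\delta^cd^C)$. Take for $d$ a small power of $1/\delta$. ∎

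### 4.2. The linear control problem

In the rest of this section, $L$ is the operator of the slow phase and $\Pi_R$ is its spectral projection onto the Dirichlet eigenvalues of $-L$ that are at most $R^2$. We fix an eigenfunction of the form
$$
\Phi=\varphi(x_1)\Sigma_*,\qquad\Sigma_*=\Sigma_{(1,\dots,1,l)},\qquad-L\Phi=\mu\Phi,\qquad\|\Phi\|_2=1,\qquad\mu\le2k^2.\tag{4.2}
$$
We translate the starting time of the control to $0$ and put
$$
V=e^{-\mu(t+\sigma)}\Phi,\qquad\beta(x',t)=(1-\theta)V_{nn}(h,x',t).
$$
Let $\mathcal D_h$ denote the Dirac mass at $x_1=h$. To first order, a displacement $\gamma$ produces the source $\beta\gamma\,\mathcal D_h$.

**Lemma 4.2.** *Let $\xi=\Pi_R\xi$ and $\|\xi\|_2\le\varepsilon$. There are a control of size $\varepsilon$ and a continuous function $w$ with zero lateral values such that*
$$
\partial_tw-Lw=\beta\gamma\,\mathcal D_h,\qquad w=0\ \text{ for }t\le0,\qquad w=e^{tL}\xi\ \text{ for }t\ge\sigma.
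$$
*On each side of $\{x_1=h\}$, the $W^{2,1}_\infty$ norm of $w$ is at most $K\varepsilon$.*

*Proof.* The rank of $\Pi_R$ is at most $CR^n\le K$. By linearity, we may assume that $\xi/\varepsilon$ is a normalized eigenfunction with factor $\Sigma_\nu$ and eigenvalue $\mu'\le R^2$. Then $|\nu|\le CR$.

**Step 1: Division by $\Sigma_*$.** Obtain $\nu'$ from $\nu$ by replacing $\nu_n$ with $\nu_n'=\nu_n+2i_0l$, where $i_0\ge1$ is the least integer such that $\theta(\nu_n')^2\ge R^2$. Then $|\nu'|\le CR$. Telescoping gives
$$
\Sigma_\nu-\Sigma_{\nu'}=\mathcal T\,\Sigma_*,\qquad\mathcal T=-2\prod_{1<i<n}\frac{\sin\nu_ix_i}{\sin x_i}\;\sum_{i=0}^{i_0-1}\cos\big((\nu_n+(2i+1)l)x_n\big).
$$
We can expand $\mathcal T=\sum_d\mathcal T_d\prod_{i\ge2}\cos d_ix_i$, with $|d|\le CR$, $d_n\ge1$ and $\sum|\mathcal T_d|\le K$.

**Step 2: Functions of $\partial_t$.** Choose a Gevrey cutoff $\chi$ with $\chi=0$ for $t\le0$, $\chi=1$ for $t\ge\sigma$, and $|\chi^{(i)}|\le(C/\sigma)^i(i!)^{3/2}$. For an entire function $Y$ satisfying
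$$
|Y(z)|\le Ke^{C|z|^{1/2}},\tag{4.3}
$$
define
$$
\langle Y\rangle(t)=e^{-\mu't}\sum_{i\ge0}\frac{Y^{(i)}(-\mu')}{i!}\chi^{(i)}(t).
$$
Cauchy's estimate on circles of radius $i^2$ gives
$$
|\langle Y\rangle|\le K\sum_i(C/\sigma)^i(i!)^{-1/2}\le Ke^{C/\sigma^2}\le K.
$$
Moreover, $\partial_t\langle Y\rangle=\langle zY\rangle$. The function $\langle Y\rangle$ vanishes for $t\le0$ and equals $Y(-\mu')e^{-\mu't}$ for $t\ge\sigma$.

The class (4.3) is closed under products and under shifts of size $O(R^2)$. For $|d|\le CR$, it contains the solutions of $Y''=(z+\kappa_d)Y$ with Cauchy data of size one independent of $z$. It also contains their first two $x_1$-derivatives, uniformly for $x_1\in[-1,4]$.

**Step 3: The function $w$.** Let $Y_0,Y_\pi$ solve $Y''=(z+\kappa_\nu)Y$ with
$$
Y_0(0)=Y_\pi(\pi)=0,\qquad Y_0'(0)=-Y_\pi'(\pi)=1.
$$
Put $\mathcal Y_\nu=Y_0(\min\{x_1,h\})\,Y_\pi(\max\{x_1,h\})$ and $J_\nu(z)=Y_0(\pi,z)$. Since $J_\nu$ is the Wronskian, $(z-\partial_{11}+\kappa_\nu)\mathcal Y_\nu=J_\nu\mathcal D_h$. Define $\mathcal Y_{\nu'}$ and $J_{\nu'}$ in the same way. Then
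$$
\mathbf w=J_{\nu'}\mathcal Y_\nu\Sigma_\nu-J_\nu\mathcal Y_{\nu'}\Sigma_{\nu'}\qquad\text{satisfies}\qquad(z-L)\mathbf w=J_\nu J_{\nu'}\mathcal T\,\Sigma_*\mathcal D_h.
$$

Now let $z=-\mu'$. Then $J_\nu=0$, and $Y_0,Y_\pi$ are proportional, so $\mathcal Y_\nu=Y_0(h)Y_\pi$. Also $J_{\nu'}\ge\pi$, because $\kappa_{\nu'}\ge\mu'$. Since $Rh$ is small, $Y_0\ge x_1/2$ on $[0,h]$ and $Y_\pi\ge(\pi-x_1)/2$ on $[\pi-h,\pi]$. Hence $\|\mathbf w(\cdot,-\mu')\|_2\ge1/K$, and
$$
\xi=\zeta\,\mathbf w(\cdot,-\mu')\qquad\text{for some }|\zeta|\le K\varepsilon.
$$
The same lower bound near $x_1=0$, together with (4.3), gives $|\varphi(h)|\ge1/K$.

Set $w=\zeta\langle\mathbf w\rangle$. Since $\beta=-(1-\theta)l^2e^{-\mu(t+\sigma)}\varphi(h)\Sigma_*$, the function $w$ has the required properties with
$$
\gamma=\zeta'e^{\mu t}\langle J_\nu J_{\nu'}\rangle\,\mathcal T\qquad\text{for some }|\zeta'|\le K\varepsilon.
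$$

**Step 4: The control.** Let $X_d(x_1,z)$ solve $X''=(z+R^2+\mu+\kappa_d)X$ with $X(h)=1$ and $X'(h)=0$. Put
$$
W=-\zeta'm(t)e^{\mu t}\sum_d\frac{\mathcal T_d}{d_n^2}\,\langle J_\nu J_{\nu'}X_d\rangle\prod_{i\ge2}\cos d_ix_i.
$$
Since $m'=R^2m$, we have $\partial_tW=LW$. Also $W_{nn}=m\gamma$ at $x_1=h$. Because $J_\nu(-\mu')=0$, the function $W$ vanishes for $t\notin(0,\sigma)$. The bounds in Definition 3.2 follow from Step 2. ∎

### 4.3. The nonlinear control problem

In the next two statements, $A>0$ is the amplitude of $v$. We assume that, at all times considered,
$$
\|v(t)\|_{C^\alpha}\le B\le\min\{e^{3\Gamma_3P}A,\ \eta_{j+1}^2\}.\tag{4.4}
$$

**Proposition 4.3.** *Let $[-\sigma,2\sigma]$ lie in the slow phase, with $[-\sigma,0]$ quiet. Suppose that $\|v(-\sigma)-A\Phi\|_2\le Ae^{-c_0P/2}$. Let $\|\xi\|_2\le\varepsilon A$, with $\varepsilon$ as in Definition 3.2. Then there is a control starting at $0$ for which*
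$$
\big\|v(2\sigma)-e^{3\sigma L}(v(-\sigma)+\xi)\big\|_2\le e^{-c_1P}\varepsilon A,\qquad c_1=\frac{c_0}{8p}.
$$

*Proof.* Take the control and the function $w$ that Lemma 4.2 associates with $e^{\sigma L}\Pi_R\xi/A$. Put
$$
V_1=e^{(t+\sigma)L}\Pi_R\big(v(-\sigma)/A-\Phi\big),\qquad\text{so that}\qquad|D^2V_1|\le Ke^{-c_0P/2}.
$$
We first spread the Dirac mass over the region swept by the interface. With $y=x_1-h$, let
$$
\Xi(y,\gamma)=\tfrac12\big((y-\gamma)^+\big)^2-\tfrac12(y^+)^2+\gamma y^+,\qquad\iota=\mathbf 1_{\{y<\gamma\}}-\mathbf 1_{\{y<0\}}.
$$
Then $\tilde a-a=(1-\theta)\iota$ and $\Xi_{yy}=\gamma\mathcal D_h-\iota$. We have $|\Xi|\le\gamma^2$, $|\Xi_y|+|\Xi_\gamma|\le2|\gamma|$ and $|\Xi_{y\gamma}|+|\Xi_{\gamma\gamma}|\le2$. Also $\Xi=0$ for $y\le-|\gamma|$, and $\Xi=\gamma^2/2$ for $y\ge|\gamma|$. Since $|\gamma|<h$, the function
$$
\bar w=V+V_1+w+\beta\Big(\Xi(y,\gamma)-\frac{\gamma^2x_1}{2\pi}\Big)
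$$
has zero lateral values. The jumps of the $x_1$-derivatives of the last two terms cancel. So $\bar w\in W^{2,1}_\infty$, $|D^2\bar w|\le K$, and
$$
\partial_t\bar w-\tilde L\bar w=\iota\,\big(\beta-(1-\theta)\bar w_{nn}\big)+O(K\varepsilon^2).
$$
Where $\iota\ne0$ we have $|y|+|y-\gamma|\le K\varepsilon$. There the definition of $\beta$ gives $|\beta-(1-\theta)\bar w_{nn}|\le Ke^{-c_0P/2}$.

As $A\le CB$, we may apply (4.1) to $A\bar w$. We obtain
$$
\big|(\partial_t-a_{ij}\partial_{ij})(v/A-\bar w)\big|\le f_*(y-\gamma)+f_0,\qquad\|f_0\|_{L^{n+1}}\le K\varepsilon^2,
$$
where $f_*=K\mathbf 1_{[-\omega,\omega]}+Ke^{-c_0P/2}\mathbf 1_{[-K\varepsilon,K\varepsilon]}$. Note that $\|f_*\|_{L^1}\le K\varepsilon e^{-2c_1P}$.

The term $f_*$ is absorbed by a barrier. Let $\lambda_0$ be the lower ellipticity constant of $(a_{ij})$. Let $\Theta\geq 0$ solve $-\lambda_0\Theta''=f_*$ on $(-1,4)$ with zero boundary values, so that $|\Theta|+|\Theta'|\le C\|f_*\|_{L^1}$. Since $|\nabla(y-\gamma)|\ge1$ and $|\partial_t\gamma|+|D^2\gamma|\le1$,
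$$
(\partial_t-a_{ij}\partial_{ij})\,\Theta(y-\gamma)\ge f_*(y-\gamma)-C\|f_*\|_{L^1}.
$$

By (3.1), $\|e^{\sigma L}(I-\Pi_R)\|_{L^2\to L^\infty}\le K\delta$. Together with Lemma 4.1, this gives $|v/A-\bar w|\le\delta^c$ at $t=0$. Applying (E2) to $\pm(v/A-\bar w)-\Theta(y-\gamma)$, we get
$$
|v/A-\bar w|\le K\varepsilon e^{-2c_1P}\qquad\text{for }0\le t\le2\sigma.
$$
Finally, $\bar w(2\sigma)=A^{-1}e^{3\sigma L}\Pi_R(v(-\sigma)+\xi)$, and removing $\Pi_R$ costs at most $\delta^c$. ∎

**Corollary 4.4 (Steering).** *Let $[r,r+\tau]$ lie in the slow phase, with $r$ quiet. Suppose that $v(r)$ and a function $\bar v$ both lie within $CAe^{-c_0P}$ of $A\Phi$ in $L^2$. Then there are controls, active only within $[r,r+\tau/2]$, such that*
$$
\|v(t)-S(t,r)\bar v\|_\infty\le Ae^{-(\Gamma_3-1)P}
$$
*for $t\ge r+\tau$ in this cycle and the next, as long as no further control is used.*

*Proof.* At time $r+3i\sigma$ put $A^{(i)}=Ae^{-3i\mu\sigma}$, $\xi_i=e^{3i\sigma L}\bar v-v(r+3i\sigma)$ and $\varepsilon_i=\|\xi_i\|_2/A^{(i)}$. For bounded $i$, the function $e^{3i\sigma L}\bar v$ lies within $KA^{(i)}e^{-c_0P}$ of $A^{(i)}\Phi$. So as long as $\varepsilon_i\ge e^{-\Gamma_3P}$, Proposition 4.3 applies with $\xi=\xi_i$ and gives $\varepsilon_{i+1}\le e^{-c_1P/2}\varepsilon_i$.

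After at most $2\Gamma_3/c_1+1$ steps we have $\varepsilon_i<e^{-\Gamma_3P}$. These steps take time $O(\sigma)\le\tau/2$. We conclude by (3.1) and Lemma 4.1, applied once in each cycle. ∎

## 5. The frequency cascade

We use two normalized eigenfunctions of the $j$-th slow phase, both of the form (4.2).

- $\Phi_j$ has $\nu=(1,\dots,1)$ and is the $k$-th eigenfunction in $x_1$. Its eigenvalue is $k^2+O(1)$.
- $\Psi_j$ has $\nu=(1,\dots,1,\ell)$, with $\ell=\lceil bk\rceil$, and is the first eigenfunction in $x_1$. Testing with a function supported in $\{x_1>h\}$ shows that its eigenvalue is $\theta\ell^2+O(1)=(b^{-2}+o(1))k^2$.

In the fast phase, every function with the same factor $\Sigma_\nu$ as $\Psi_j$ decays in $L^2$ at a rate of at least $b^2k^2$. The next lemma carries the other mode through the changes of phase. Put $r_j=s_j+\tau$.

**Lemma 5.1.** *Let $0\le t'\le s_j$, with $s_j-t'\le C\tau$. There are a sine polynomial $\xi$ of degree at most $Ck$, with $\|\xi\|_2=1$, and a number $\zeta$ such that*
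$$
\|S(r_j,t')\xi-\zeta\Phi_j\|_\infty\le K\zeta e^{-(b-1)P},\qquad e^{-bk^2(s_j-t')-(1+o(1))P}\le\zeta\le1.
$$

*Proof.* We work with functions $\varphi(x_1,t)\Sigma_\nu$, where $\nu=(1,\dots,1)$. Let $\bar k=\lceil\sqrt b\,k\rceil$. Let $\Pi$ be the projection onto the first $\bar k$ eigenfunctions of $-\partial_{11}+\kappa_\nu$, with $\kappa_\nu$ taken from the $j$-th slow phase. The $i$-th eigenvalue of this operator lies in $[i^2,i^2+n]$. At any other time the potential differs from this one by at most $1$. Hence $X=\|\Pi\varphi\|_2$ and $Y=\|(I-\Pi)\varphi\|_2$ satisfy
$$
X'\ge-(\bar k^2+n)X-(X+Y),\qquad Y'\le-(\bar k+1)^2Y+(X+Y).
$$
For large $k$ this gives $(X-Y)'\ge-(\bar k^2+n+2)(X-Y)$. So the cone $\{Y\le X\}$ is invariant, and in it $X'\ge-(\bar k^2+n+2)X$.

Let $\mathcal V$ be the span of $\sin ix_1$ for $i\le\bar k$. The potential is bounded and the spectral gap is of order $\bar k$. So $\Pi$ differs by $O(1/\bar k)$ from the orthogonal projection onto $\mathcal V$, and $\mathcal V$ lies in the cone. The map $\varphi(t')\mapsto\Pi\varphi(s_j)$ is therefore injective on $\mathcal V$. By counting dimensions, it is onto the range of $\Pi$.

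Choose a unit vector $\xi\in\mathcal V\,\Sigma_\nu$ whose image is $\zeta_0\Phi_j$ with $\zeta_0>0$. Then
$$
\tfrac12e^{-(\bar k^2+n+2)(s_j-t')}\le\zeta_0\le1.
$$
The remaining part of $S(s_j,t')\xi$ has norm at most $\zeta_0$, and on $[s_j,r_j]$ it decays at a rate of at least $bk^2$. By (3.1), the lemma holds with $\zeta=\zeta_0e^{-\mu\tau}$, where $\mu$ is the eigenvalue of $\Phi_j$. ∎

### Proof of Theorem 1.2

We choose the controls one after another, which is allowed by part 2 of Proposition 3.3. No control is used in $[t_j,r_j]$. We show by induction that there are numbers $A_j$ with
$$
0<A_j\le\eta_j^3,\qquad\|v(r_j)-A_j\Phi_j\|_\infty<A_je^{-c_0P_j},\qquad\|v(r_j-\sigma_j)\|_\infty<A_je^{\Gamma_3P_j}.\tag{5.1}
$$

**Step 1: The initial data.** For $j=j_0$, take $\xi$ and $\zeta$ from Lemma 5.1 with $t'=0$. Put
$$
f_1=U_{j_0},\qquad f_2=f_1+\eta^3\xi,\qquad A_{j_0}=\eta^3\zeta.
$$
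Since $\|\xi\|_{C^1}\le K$ and $\zeta\ge e^{-2P}$, Lemmas 4.1 and 5.1 give (5.1). By comparison, (5.1) persists under uniformly small changes of $f_2$ that keep its boundary values. This is the only property of $f_2$ used below, so the last assertion of the theorem will follow as well.

**Step 2: From $\Phi_j$ to $\Psi_j$.** Assume (5.1). By (E3), whatever controls are used later,
$$
\|v(t)\|_{C^\alpha}\le B:=KA_je^{\Gamma_3P}\qquad\text{for }t\ge r_j.
$$
Thus (4.4) holds for every $A\ge A_je^{-\Gamma_3P}$.

Apply Corollary 4.4 at time $r_j$, with $\Phi=\Phi_j$ and $\bar v=A_j(\Phi_j+e^{-P}\Psi_j)$. Let $r'=r_j+\Gamma_1\tau$. Since $(1-b^{-2})\Gamma_1=3$,
$$
S(r',r_j)\bar v=A'\big(\Psi_j+e^{-(2+o(1))P}\Phi_j\big),\qquad A'=A_je^{-(1+b^{-2}\Gamma_1+o(1))P}.
$$
By the choice of $\Gamma_3$, it follows that $\|v(r')-A'\Psi_j\|_2\le A'e^{-P}$.

**Step 3: From $\Psi_j$ to $\Phi_{j+1}$.** Take $\xi$ and $\zeta$ from Lemma 5.1 for the index $j+1$, with $t'=r'$. Note that $r'+\tau=s_j'$. So we may apply Corollary 4.4 at time $r'$, with $\Phi=\Psi_j$ and $\bar v=A'(\Psi_j+e^{-P}\xi)$.

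Put $A_{j+1}=A'e^{-P}\zeta$. Since $s_{j+1}-r'=(1+\Gamma_2+o(1))\tau$,
$$
A_{j+1}\ge A'e^{-(2+b+b\Gamma_2+o(1))P},\qquad\text{and so}\qquad e^{-(\Gamma_3-3)P}\le\frac{A_{j+1}}{A_j}\le e^{-2P}.\tag{5.2}
$$
The difference $v(r_{j+1})-A_{j+1}\Phi_{j+1}$ consists of three terms.

- The error in Lemma 5.1 contributes at most $KA_{j+1}e^{-(b-1)P}$.
- The error in Corollary 4.4 contributes at most $A'e^{-(\Gamma_3-1)P}\le A_{j+1}e^{-2P}$.
- The old mode has passed through the fast phase, so it contributes at most $KA'e^{-b^2\Gamma_2P}$. Since $(b^2-b)\Gamma_2=4+b$, this is at most $A_{j+1}e^{-(2-o(1))P}$.

This proves the middle inequality of (5.1) for $j+1$. The other two follow from (5.2), from $\eta_j/\eta_{j+1}\le K$, and from $\|v(t)\|_\infty\le KA_j$ for $t\ge r_j$.

**Step 4: Conclusion.** By part 1 of Proposition 3.3, the lateral data of consecutive cycles join smoothly. By (2.1), $g$ and all its derivatives tend to zero as $t\uparrow T_*$. Extended by zero, $g$ belongs to $C^\infty(\overline\Omega\times[0,T])$.

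In the $j$-th cycle we have $|u_1|\le K\eta_j$, and after time $r_j$ we have $|v|\le KA_j$. So $u_1$ and $u_2$ both vanish at time $T_*$, and by uniqueness they vanish afterwards. On the other hand, $v(r_j)\not\equiv0$ for every $j$, by (5.1). Forward uniqueness then shows that $v(t)\not\equiv0$ for every $t<T_*$. ∎

## Appendix A. Two lemmas on the heat equation

We use the null controllability of the heat equation in the following form [FI, FZ]. Let $\mathcal B$ be a ball and $\mathcal O\subset\mathcal B$ a nonempty open set. Every $w_0\in L^2(\mathcal B)$ can be driven to zero in time $s\le1$, under Dirichlet conditions, by a source supported in $\mathcal O$ whose $L^2$ norm is at most $e^{C/s}\|w_0\|_2$.

**Lemma A.1.** *Let $D_1\Subset D_2$ be open cubes in any dimension, and let $0<\sigma\le1$. Let $w$ be bounded and caloric in $D_2\times(0,\sigma)$. Then there is a caloric function $\hat w$ in $D_1\times(0,\sigma)$ such that*
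$$
\hat w=w\ \text{ for }t\le\sigma/4,\qquad\hat w=0\ \text{ for }t\ge3\sigma/4,\qquad|\hat w|\le e^{C/\sigma}\|w\|_\infty,
$$
*where $C$ depends only on the cubes.*

*Proof.* Take $\phi\in C_c^\infty(D_2)$ equal to $1$ near $\overline{D_1}$, a ball $\mathcal B\supset\overline{D_2}$, and $\mathcal O=\mathcal B\setminus\overline{D_2}$. Let $\hat w=\phi w$ until time $\sigma/4$. Then drive it to zero by time $3\sigma/4$, and extend it by zero. Near $\overline{D_1}$ this is a distributional solution of the heat equation on all of $(0,\sigma)$. The bound follows from the energy inequality and interior estimates. ∎

The second lemma is an elementary version, valid up to the boundary of the cube, of the small perturbation theorems of Savin [S] and Y. Wang [YW].

**Lemma A.2.** *Let $H(N,x,t)$ be uniformly elliptic, with $H=\operatorname{tr}N$ for $|N|\le\eta_0$. Let $z$ be a classical solution of $\partial_tz=H(D^2z,x,t)$ in $\Omega\times(0,s]$, where $\sigma\le s\le1$. Assume that $z$ is continuous up to the boundary and has zero lateral values. There is $c_*>0$, depending only on $n$ and the ellipticity constants, such that if $|z|\le c_*\eta_0\sigma$, then $z$ is caloric for $t>\sigma/2$.*

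*Proof.* Let $\sigma_i=2^{-i-3}\sigma$ and $\epsilon_i=4^{-i}c_*\eta_0\sigma$. Let $T_0=0$ and $T_{i+1}=T_i+(1+\varsigma)\sigma_i$, with $\varsigma\in(0,1)$ to be chosen. Then $T_i\le\sigma/2$. Starting from $z_0=0$, we construct caloric functions $z_i$ with zero lateral values such that
$$
|z-z_i|\le\epsilon_i,\qquad|D^2z_i|\le(1-2^{-i})\eta_0\qquad\text{for }t\ge T_i.
$$
Such a $z_i$ solves the same equation as $z$. By (E3), the $C^\alpha$ seminorm of $z-z_i$ for $t\ge T_i+\sigma_i$ is at most $C\epsilon_i\sigma_i^{-\alpha/2}$.

Let $z_{i+1}$ be the caloric function that equals $z$ at time $T_i+\sigma_i$. By odd reflection, $z_{i+1}-z_i$ obeys the same Hölder bound, and
$$
|D^2(z_{i+1}-z_i)|\le\frac{C\epsilon_i}{\varsigma\sigma_i}\le C\varsigma^{-1}c_*2^{-i}\eta_0\qquad\text{for }t\ge T_{i+1}.
$$
The two Hölder bounds give $|z-z_{i+1}|\le C\varsigma^{\alpha/2}\epsilon_i$ at time $T_{i+1}$.

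Choose $\varsigma$ so that this is at most $\epsilon_{i+1}$. Then choose $c_*$ so that the required bound on $D^2z_{i+1}$ holds. By comparison, $|z-z_{i+1}|\le\epsilon_{i+1}$ for all $t\ge T_{i+1}$. Thus $z$ is a uniform limit of caloric functions for $t\ge\sigma/2$. ∎
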